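\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Positive product formulas for Hall-Littlewood polynomials of all root systems and for Heckman-Opdam functions of type $A_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove positive product formulas for two families of special functions in which the size of the underlying field is a continuous parameter. In the non-archimedean case we show that the product of two tempered Macdonald spherical functions is a probability mixture of such functions for every real value $q>1$ of the cardinality of the residue field. In particular, the Hall-Littlewood polynomials of every root system satisfy a positive product formula for all $0<t<1$. The proof uses perverse sheaves on real hyperplane arrangements and the Gelfond-Schneider theorem.

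In the archimedean case we obtain positive product formulas for the Heckman-Opdam and Bessel functions of type $A_3$ for all real multiplicities $k\ge1$. Thus $\beta$-multiplication and $\beta$-addition of $4\times4$ matrices are given by probability measures for all $\beta\ge2$.
\end{abstract}

\section{Introduction}

The spherical functions of semisimple groups belong to families of special functions which depend analytically on multiplicity parameters. In the group cases they satisfy product formulas with probability measures, and it is a long-standing problem whether this positivity survives at other parameters. For the Bessel functions of Dunkl theory the conjecture is stated in Remark 3.23 of \cite{RV}. In type $A$ it is the positivity problem for the $\beta$-addition and $\beta$-multiplication of random matrices, with $\beta=2k$; see \cite{GM}.

In higher rank, continuous series of positive product formulas were found by R\"osler \cite{R1}, \cite{R2}, Remling and R\"osler \cite{RR}, and Voit \cite{V}. They are of type $B$ or $BC$ and interpolate the dimension of a Grassmann manifold and, in \cite{V}, the degree of a line bundle. The field is always one of $\R,\C,\mathbb H$, so the multiplicity of the roots $\pm e_i\pm e_j$ remains $1/2$, $1$ or $2$. For general root systems the case $k=1$ is known \cite{BBO}, and positive Laplace representations of the Heckman-Opdam functions were obtained recently in \cite{MS}.

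In this paper we interpolate the field itself. The size of a non-archimedean field is the cardinality $q$ of its residue field, and the size of an archimedean one is its real dimension $2k$.

Sections 2--4 treat the non-archimedean problem for all root systems. Let $\varphi_\lambda(z)$ be Macdonald's spherical functions, with $\lambda$ a dominant coweight and $z$ in the compact torus $\T$. For equal parameters these are the normalized Hall-Littlewood polynomials with $t=1/q$. We prove in Theorem \ref{mainA} that for every real $q>1$,
\begin{equation}\label{intro}
\varphi_\lambda(x)\varphi_\lambda(y)=\int_\T\varphi_\lambda(z)\,d\mu_{x,y}(z)\qquad(x,y\in\T)
\end{equation}
with probability measures $\mu_{x,y}$ which do not depend on $\lambda$. The formula in the other variable, which linearizes $\varphi_\lambda(z)\varphi_\nu(z)$, is known to be positive for real $q>1$; see Parkinson \cite{P1}. Formula (\ref{intro}) follows from representation theory if $q$ is a prime power, from a crude estimate if $q$ is large, and from \cite{RaV} in rank one. Our result shows that no gap of Wallach type occurs as $q\downarrow1$. We may therefore pass to the limit, and we obtain positivity for the wave functions of Yang's system studied by Heckman and Opdam \cite{HO}.

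The density of $\mu_{x,y}$ is a diagonal entry of a finite Hermitian matrix which depends continuously on $q$. We show that the rank of this matrix is constant for $q>1$. Positivity at a single prime power then gives positivity for all $q$.

Sections 5 and 6 treat the archimedean problem. We do not settle it in general. We prove it for the root system $A_3$ and all real $k\ge1$ in Theorem \ref{mainB}. To this end we construct a substitute for Hermitian $4\times4$ matrices over a field of dimension $2k$. Its construction rests on a factorization of the Fricke polynomial for three matrices in $SL_2$.

Several ingredients have predecessors. Sums of braid operators over Coxeter groups, and the inclusion-exclusion identity for them, appear in \cite{BS}. Comparing the Betti and de Rham descriptions of a jump locus by transcendence theory is an idea of Simpson \cite{Si}; see also \cite{BW}. The relation between intersection complexes and the matrices of Lemma \ref{KSlemma} goes back, for local systems of rank one, to \cite{BFS}. Deriving a product formula from a self-adjoint conditional expectation which preserves polynomials is the method of \cite{CGL}. The continuation of Wishart distributions and the use of Carlson's theorem follow \cite{R1}, \cite{R2} and \cite{V}.

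\section{Macdonald's spherical functions and the principal series}

Let $R$ be an irreducible reduced root system of rank $n$ with Weyl group $W_0$. Let $\Lambda$ be a lattice between the coroot and the coweight lattice, and $\Lambda^+$ its set of dominant elements. We write $\tau_\lambda$ for the translation by $\lambda$. The group $W^e:=\Lambda\rtimes W_0$ equals $W\rtimes\Omega$, where $W$ is the affine Weyl group with its set $S$ of Coxeter generators, and $\Omega$ is the finite group of elements of length zero.

Fix labels $L:S\to\{1,2,\dots\}$ which agree on generators that are conjugate in $W^e$. For real $q>1$ put $q_s:=q^{L(s)}$, and let $q_w$ be the product of the $q_s$ along a reduced word for $w$. The Hecke algebra $H_q$ has the basis $(T_w)_{w\in W^e}$, the relations
$$T_wT_{w'}=T_{ww'}\quad\text{if }\ell(ww')=\ell(w)+\ell(w'),\qquad (T_s-q_s)(T_s+1)=0,$$
and the involution $T_w^*=T_{w^{-1}}$.

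We call $(R,\Lambda,L)$ \emph{admissible} if, for some prime power $q_0$, the algebra $H_{q_0}$ with this basis is the Iwahori-Hecke algebra of a semisimple group over a non-archimedean local field. The choice $L\equiv1$ is always admissible; it belongs to the split groups. The other groups in the tables of \cite{Ti} provide unequal labels, including families of type $BC_n$. If the diagram is of type $\tilde A_1$ or $\tilde C_n$ and its end nodes have different labels, we choose the origin such that the affine node has the smaller label.

We need a model of the principal series. In the orthonormal basis $e_w=q_w^{-1/2}T_w$, the regular representation is given by $T_\omega e_w=e_{\omega w}$ for $\omega\in\Omega$ and
\begin{equation}\label{regular}
T_se_w=q_s^{1/2}e_{sw}+\begin{cases}0&\text{if }\ell(sw)>\ell(w),\\ (q_s-1)e_w&\text{otherwise.}\end{cases}
\end{equation}
Replace the condition in (\ref{regular}) by $\ell(sw\tau_\nu)>\ell(w\tau_\nu)$, where $\nu\in\Lambda^+$ is sufficiently far from the walls. The new condition does not depend on $\nu$. We obtain a representation of $H_q$ which commutes with right translations by $\Lambda$. For $z\in\T:=\mathrm{Hom}(\Lambda,U(1))$, let $M(z)$ be its quotient by the relations $e_{w\tau_\lambda}=z^\lambda e_w$. We declare $(e_u)_{u\in W_0}$ to be an orthonormal basis, so the Hilbert space $M(z)$ does not depend on $q$.

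\begin{lemma}\label{principal}
\begin{enumerate}
\item[\rm(1)] $M(z)$ is a $*$-representation of $H_q$, and each $T_w$ depends continuously on $(q,z)$.
\item[\rm(2)] For $I\subsetneq S$, the restriction of $M(z)$ to the Hecke algebra of the finite group $W_I$ is a direct sum of $|W_0|/|W_I|$ regular representations.
\item[\rm(3)] On $M(z)$ we have $\|T_w\|\le C(1+\ell(w))^Nq_w^{1/2}$, where $C,N$ are uniform in $w$ and $z$ and locally uniform in $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $W_I\cap\Lambda$ is trivial, the vectors $e_{uw}$ $(u\in W_I)$ are orthonormal for each $w$. The coset $W_Iw\tau_\nu$ has a unique shortest element, so these vectors span a regular representation. This proves (2). It also shows that the $T_s$ are self-adjoint. The $T_\omega$ are unitary, and (1) follows.

The elements $\theta_\lambda:=q_{\tau_\lambda}^{-1/2}T_{\tau_\lambda}$ $(\lambda\in\Lambda^+)$ extend to Bernstein's homomorphism $\lambda\mapsto\theta_\lambda$ on $\Lambda$. We have $\theta_\lambda e_1=z^\lambda e_1$, and $T_ue_1=q_u^{1/2}e_u$ for $u\in W_0$. Hence $M(z)$ is the principal series module induced from $z$, whose weights are the $W_0$-conjugates of $z$. The commuting matrices $\theta_\lambda$ thus have unimodular eigenvalues. Writing those which belong to a basis of $\Lambda$ in triangular form, we see that $\|\theta_\lambda\|$ grows polynomially, with the asserted uniformity. Finally, each $T_w$ arises from some $T_{\tau_\lambda}$ with $\lambda\in\Lambda^+$ by multiplication with a bounded number of factors $T_s^{\pm1}$. This gives (3).
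\end{proof}

Let $W_0(q):=\sum_{u\in W_0}q_u$. The unit vector $v:=W_0(q)^{-1/2}\sum_{u\in W_0}q_u^{1/2}e_u$ satisfies $T_uv=q_uv$ for $u\in W_0$. For $\lambda\in\Lambda^+$ define
$$\varphi_\lambda(z):=q_w^{-1}\langle T_wv,v\rangle_{M(z)}\quad(w\in W_0\tau_\lambda W_0),\qquad
N_\lambda:=\frac1{W_0(q)}\sum_{w\in W_0\tau_\lambda W_0}q_w .$$
We recall the following facts from \cite{M1}, \cite{M3} and \cite{P2}. The $\varphi_\lambda$ form a basis of the $W_0$-invariant trigonometric polynomials on $\T$, with $\varphi_0=1$ and $\overline{\varphi_\lambda(z)}=\varphi_\lambda(\bar z)$. They satisfy
\begin{equation}\label{orth}
\int_\T\varphi_\lambda\overline{\varphi_\nu}\,d\pi=\delta_{\lambda\nu}/N_\lambda
\end{equation}
for the probability measure $d\pi=\mathrm{const}\cdot|c(z)|^{-2}dz$, where $c$ is Macdonald's $c$-function. For $L\equiv1$ and $t=1/q$, with $\rho$ the half sum of the positive roots,
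\begin{equation}\label{HL}
\varphi_\lambda(z)=\frac{t^{\langle\rho,\lambda\rangle}}{W_0(t)}\sum_{u\in W_0}c(uz)(uz)^\lambda,\qquad
c(z)=\prod_{\alpha>0}\frac{1-tz^{-\alpha^\vee}}{1-z^{-\alpha^\vee}} .
\end{equation}
These are the normalized Hall-Littlewood polynomials. In this case $N_\lambda=q^{2\langle\rho,\lambda\rangle}W_0(t)/W_\lambda(t)$, where $W_\lambda(t)$ is the Poincar\'e polynomial of the stabilizer of $\lambda$.

\section{A constant rank theorem for finite Hecke algebras}

On the tensor product of three Hecke modules we consider the operators
\begin{equation}\label{defB}
B_w:=q_w^{-2}\,T_w\otimes T_w\otimes T_w,\qquad P_I:=\sum_{w\in W_I}B_w\quad(I\subsetneq S).
\end{equation}
They satisfy $B_wB_{w'}=B_{ww'}$ whenever the lengths add. The aim of this section is the following result.

\begin{proposition}\label{constrank}
Let $I\subsetneq S$. On the third tensor power of the regular representation of the Hecke algebra of $W_I$, the rank of $P_I$ is independent of $q\in\,]1,\infty[$.
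\end{proposition}

We first describe such ranks geometrically. Consider a finite arrangement of linear hyperplanes in $\R^m$ with intersection $\{0\}$, and a local system $\mathcal L$ on the complement of the complexified hyperplanes. For chambers $A,B$ let $\phi_{AB}:\mathcal L_A\to\mathcal L_B$ be the transport along a minimal gallery, where each wall is passed by a positive half turn. Let $IC(\mathcal L)$ be the intermediate extension of $\mathcal L$ to $\C^m$. Its characteristic cycle is a sum of conormal spaces of intersections of hyperplanes.

\begin{lemma}\label{KSlemma}
The rank of the block matrix $(\phi_{AB})_{A,B}$, indexed by the chambers, is the sum of the multiplicities in the characteristic cycle of $IC(\mathcal L)$.
\end{lemma}

\begin{proof}
We use the main theorem of Kapranov and Schechtman \cite{KS}. It identifies the category of perverse sheaves which are smooth along the arrangement with a category of diagrams. A diagram consists of finite-dimensional spaces $E_C$, indexed by the real faces $C$, and two functorial families of maps $\gamma_{C'C}:E_{C'}\to E_C$ and $\delta_{CC'}:E_C\to E_{C'}$ for $C'\subset\overline C$. With $\phi_{AB}:=\gamma_{0B}\delta_{A0}$, the conditions are:
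\begin{enumerate}
\item[(a)] $\gamma_{C'C}\delta_{CC'}=\mathrm{id}$.
\item[(b)] $\phi_{AC}=\phi_{BC}\phi_{AB}$ if some segment from $A$ to $C$ meets $B$.
\item[(c)] $\phi_{AB}$ is invertible if $A,B$ span the same subspace and lie on opposite sides of a common face of codimension one in it.
\end{enumerate}
On the chambers one recovers the local system on the open stratum with the transports defined above; see Section 9 of \cite{KS}. Moreover, $\dim E_0$ is the sum of the multiplicities in the characteristic cycle; see (0.3)(d) of \cite{KS} and the references given there.

Take the diagram of $IC(\mathcal L)$ and the idempotents $p_C:=\delta_{C0}\gamma_{0C}$ on $E_0$. By (a), $p_{C'}p_C=p_C=p_Cp_{C'}$ for $C'\subset\overline C$. Let $C$ be a face and $A$ a chamber. A segment from $C$ to $A$ first runs through a chamber $B$ with $C\subset\overline B$. By (b),
$$p_Cp_A=p_Cp_Bp_A=p_Bp_A,\qquad p_Ap_C=p_Ap_Bp_C=p_Ap_B .$$
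Hence $E':=\sum_A\im p_A$ and $E'':=\bigcap_A\ker p_A$, with $A$ running through the chambers, are stable under all $p_C$. They define subdiagrams $(\gamma_{0C}E')_C$ and $(\gamma_{0C}E'')_C$. Condition (c) is inherited because both $\phi_{AB}$ and $\phi_{BA}$ remain injective.

The second subdiagram and the quotient by the first vanish on all chambers. An intermediate extension has no nonzero subobject or quotient supported on the hyperplanes. Therefore $E'=E_0$ and $E''=0$. The block matrix is thus the composition of a surjection $\bigoplus_AE_A\to E_0$ with an injection $E_0\to\bigoplus_BE_B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{constrank}]
We allow $t=1/q$ to be any nonzero complex number. The Hecke algebra $H(t)$ of $W_I$ has generators $U_s=q_s^{-1}T_s$ with $(U_s-1)(U_s+t^{L(s)})=0$, and
$$B_s=t^{-L(s)}\,U_s\otimes U_s\otimes U_s .$$
For $0<t\le1$ the algebra $H(t)$ has a faithful $*$-representation and is semisimple. Hence it is semisimple for all but finitely many $t$.

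Consider the block matrix $V(t):=(B_{x^{-1}y})_{x,y\in W_I}$, acting on functions $W_I\to H(t)^{\otimes3}$. It preserves the constant functions, on which it acts as $P_I$, and it preserves the functions with sum zero. The ranks of both restrictions are lower semicontinuous in $t$. So it suffices to prove that $\rk V(t)$ is constant on $]0,1[$. The entries of $V(t)$ lie in $\mathbb Z[t,t^{-1}]$. Thus the set $\Sigma$ of all $t$ at which the rank is not maximal is a finite set of algebraic numbers. We show in three steps that $\Sigma$ does not meet $]0,1[$.

\emph{Step 1.} The reflection representation of the Weyl group $W_I$ and its roots $\alpha$ are defined over $\mathbb Q$. Extend $L$ to the roots by conjugation. For $\kappa\in\C$ consider the $W_I$-equivariant flat connection
$$d-\kappa\sum_{\alpha>0}L(\alpha)(1-s_\alpha)\frac{d\alpha}\alpha$$
with fibre $\C[W_I]$ on the complement of the complexified root hyperplanes. Its monodromy representation of the braid group factors through $H(t)$ with $t=e^{2\pi i\kappa}$; see \cite{BMR}. (The opposite convention for half turns only replaces $\kappa$ by $-\kappa$.) For small $\kappa$ this is the regular representation, by Tits' deformation theorem. The monodromy is entire in $\kappa$, so its character is the regular character for all $\kappa$. It is therefore the regular representation whenever $H(t)$ is semisimple.

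Take the tensor product of three copies of this connection and of the rank one connection with flat section $\prod_{\alpha>0}\alpha^{-2\kappa L(\alpha)}$. The result is
$$\nabla_\kappa=d-\kappa\sum_{\alpha>0}L(\alpha)\bigl(1-s_\alpha^{(1)}-s_\alpha^{(2)}-s_\alpha^{(3)}\bigr)\frac{d\alpha}\alpha .$$
Let $\mathcal L_\kappa$ be its local system of flat sections. If $H(t)$ is semisimple, the braid generators act on it by the $B_s$. After identifying the stalks over the chambers by equivariance, the matrix of Lemma \ref{KSlemma} for $\mathcal L_\kappa$ is then $V(t)$.

\emph{Step 2.} Let $\mathcal M_\kappa$ be the minimal extension of $\nabla_\kappa$, regarded as a holonomic module over the Weyl algebra. Let $r(\kappa)$ be the sum of the multiplicities in its characteristic cycle. As $\nabla_\kappa$ has regular singularities, the Riemann-Hilbert correspondence takes $\mathcal M_\kappa$ to $IC(\mathcal L_\kappa)$ and preserves characteristic cycles; see \cite{HTT}. By Lemma \ref{KSlemma},
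\begin{equation}\label{betti}
r(\kappa)=\rk V(e^{2\pi i\kappa})\qquad\text{if $H(e^{2\pi i\kappa})$ is semisimple.}
\end{equation}
A field automorphism $\sigma$ of $\C$ acts on the coefficients of the Weyl algebra. It transforms $\nabla_\kappa$ into $\nabla_{\sigma(\kappa)}$, because all other data are rational. The minimal extension is characterized by the absence of submodules and quotients supported on the hyperplanes. Hence $\sigma$ transforms $\mathcal M_\kappa$ into $\mathcal M_{\sigma(\kappa)}$. It also transports good filtrations and thus characteristic cycles. Therefore
\begin{equation}\label{galois}
r(\sigma(\kappa))=r(\kappa).
\end{equation}

\emph{Step 3.} Suppose that $t_0\in\Sigma\,\cap\,]0,1[$. Write $t_0=e^{2\pi i\kappa_0}=(-1)^{2\kappa_0}$ with $\kappa_0\ne0$ purely imaginary. Since $t_0$ is algebraic and $\kappa_0$ is not rational, $\kappa_0$ is transcendental by the Gelfond-Schneider theorem. Choose a transcendental $\kappa_1$ such that $t_1:=e^{2\pi i\kappa_1}\notin\Sigma$ and $H(t_1)$ is semisimple; only countably many numbers are excluded. There is an automorphism $\sigma$ of $\C$ with $\sigma(\kappa_0)=\kappa_1$. Now (\ref{betti}) and (\ref{galois}) give $\rk V(t_0)=\rk V(t_1)$. This contradicts $t_0\in\Sigma$.
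\end{proof}

\section{Product formulas for Hall-Littlewood polynomials}

Fix $z_1,z_2,z_3\in\T$, and let the operators (\ref{defB}) act on $M:=M(z_1)\otimes M(z_2)\otimes M(z_3)$. By Lemma \ref{principal}(3), $\|B_w\|\le C(1+\ell(w))^{3N}q_w^{-1/2}$. As $W^e$ has polynomial growth, the series
$$P:=\sum_{w\in W}B_w,\qquad P^e:=\sum_{w\in W^e}B_w$$
converge absolutely, uniformly in the $z_j$ and locally uniformly in $q>1$. Their sums are self-adjoint, because $B_w^*=B_{w^{-1}}$.

\begin{lemma}\label{affinerank}
The rank of $P^e$ is independent of $q\in\,]1,\infty[$.
\end{lemma}

\begin{proof}
For $I\subset S$ let $Q_I$ be the sum of the $B_w$ over all $w\in W$ with $\ell(ws)>\ell(w)$ for every $s\in I$. Then $Q_S=1$, and $P=Q_IP_I$ for $I\subsetneq S$. Every element of the infinite Coxeter group $W$ is lengthened by some generator. Inclusion-exclusion therefore gives
\begin{equation}\label{incl}
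\sum_{I\subset S}(-1)^{|I|}Q_I=0 .
\end{equation}
We claim that $\im P=\bigcap_{I\subsetneq S}\im P_I$. One inclusion follows from $P=P^*=P_IQ_I^*$. Conversely, assume that $\xi=P_I\xi_I$ for all $I\subsetneq S$. Then $Q_I\xi=P\xi_I$ for these $I$, and (\ref{incl}) shows that $\xi\in\im P$.

By Lemma \ref{principal}(2) and Proposition \ref{constrank}, each $P_I$ has constant rank on $M$. So the orthogonal projection $\Pi_I$ onto its kernel is continuous in $q$. By the claim,
$$\rk P+\rk\sum_{I\subsetneq S}\Pi_I=\dim M .$$
Both terms are lower semicontinuous in $q$, and hence both are constant.

The $B_\omega$ $(\omega\in\Omega)$ form a unitary representation which is independent of $q$ and commutes with $P$. By semicontinuity again, $P$ has constant rank on the space of $\Omega$-fixed vectors. As $P^e=(\sum_\omega B_\omega)P$, this is the rank of $P^e$.
\end{proof}

The next lemma is proved by a known argument for integrals of tempered matrix coefficients; compare Section 6.2 of \cite{SV}.

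\begin{lemma}\label{anchor}
If $(R,\Lambda,L)$ is admissible, then $P^e\ge0$ for $q=q_0$.
\end{lemma}

\begin{proof}
Let $G$ be the associated group and $\mathcal I$ an Iwahori subgroup of volume $1$. By \cite{Bo} and \cite{Ca}, $M(z_j)$ is isomorphic to the space of $\mathcal I$-fixed vectors of a unitary unramified principal series representation $\pi_j$ of $G$. By polar decomposition, the isomorphism may be chosen unitary. The double coset $\mathcal Iw\mathcal I$ has volume $q_w$, and on it the compression of $\pi_j(g)$ to $M(z_j)$ is $q_w^{-1}T_w$. Hence
\begin{equation}\label{Gint}
\langle P^e\xi,\xi\rangle=\int_G\langle(\pi_1\otimes\pi_2\otimes\pi_3)(g)\xi,\xi\rangle\,dg
\end{equation}
for $\xi=\sum_ia_i\otimes f_i\in M$, where $f_i\in M(z_3)$.

If $\pi_3$ is replaced by the left regular representation and the $f_i$ by compactly supported functions, the integral equals
$$\Bigl\|\sum_i\int_Gf_i(h)\,(\pi_1\otimes\pi_2)(h^{-1})a_i\,dh\Bigr\|^2\ge0 .$$
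Since $\pi_3$ is tempered, the matrix $(\langle\pi_3(g)f_i,f_j\rangle)_{i,j}$ is a locally uniform limit of finite sums of such matrices of the regular representation. By averaging, the approximating functions may be taken $\mathcal I$-fixed. By Theorem 2 of \cite{CHH}, all coefficients involved are then bounded by a fixed multiple of Harish-Chandra's function $\Xi$. As $\Xi^3$ is integrable, (\ref{Gint}) is nonnegative by dominated convergence.
\end{proof}

\begin{theorem}\label{mainA}
Let $(R,\Lambda,L)$ be admissible, for instance $L\equiv1$, and let $q>1$ be real. Then
$$K(x,y,z):=\sum_{\lambda\in\Lambda^+}N_\lambda\,\varphi_\lambda(x)\varphi_\lambda(y)\varphi_\lambda(z)\ \ge\ 0\qquad(x,y,z\in\T).$$
The measures $d\mu_{x,y}(z):=K(x,y,\bar z)\,d\pi(z)$ are probability measures, and
$$\varphi_\lambda(x)\varphi_\lambda(y)=\int_\T\varphi_\lambda\,d\mu_{x,y}\qquad(\lambda\in\Lambda^+,\ x,y\in\T).$$
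In particular, this holds for the Hall-Littlewood polynomials (\ref{HL}) of every root system and all $0<t<1$.
\end{theorem}

\begin{proof}
Take $(z_1,z_2,z_3)=(x,y,z)$. A continuous family of Hermitian matrices of constant rank has constant signature. By Lemmas \ref{affinerank} and \ref{anchor}, $P^e\ge0$ for all $q>1$. For $\xi=v\otimes v\otimes v$, summation over the $W_0$-double cosets gives
$$\langle P^e\xi,\xi\rangle=W_0(q)\,K(x,y,z).$$
Thus $K\ge0$, and its series converges uniformly. The product formula follows from (\ref{orth}), and the case $\lambda=0$ shows that $\mu_{x,y}$ has mass one.
\end{proof}

The $\varphi_\lambda$ separate the bounded measures on $\T/W_0$. Hence $\delta_x*\delta_y:=\mu_{x,y}$ defines a commutative, associative and probability-preserving convolution there. It has no neutral element, as the parameter of the trivial representation lies outside $\T$. We make no assertion about non-tempered parameters.

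\begin{example}
Let $R=A_1$, $L\equiv1$, and let $\Lambda$ be the coweight lattice. Summing geometric series gives
$$K(x,y,z)=\frac{1-t}{(1+t)^2}\cdot\frac{|1-tx^2|^2\,|1-ty^2|^2\,|1-tz^2|^2}{\prod_{\pm,\pm}|1-t^{1/2}xy^{\pm1}z^{\pm1}|^2}.$$
This is a limit case of the kernel of Rahman and Verma \cite{RaV}.
\end{example}

We finally let $q\downarrow1$. For regular real $\xi$ and $s$ in the Weyl chamber $C$ put
$$\psi_\xi(s):=\frac{e^{-\langle\rho,s\rangle}}{|W_0|}\sum_{u\in W_0}e^{i\langle u\xi,s\rangle}\prod_{\alpha>0}\Bigl(1+\frac1{i\langle u\xi,\alpha^\vee\rangle}\Bigr).$$
Up to the factor $e^{-\langle\rho,s\rangle}$, these are the wave functions of Yang's system with repulsive interaction. By the Plancherel theorem of \cite{HO}, the integrals below are the coefficients in the spectral decomposition of $\psi_\xi\psi_\eta$.

\begin{corollary}
For every root system and all regular real $\xi,\eta,\zeta$,
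$$\int_C\psi_\xi(s)\psi_\eta(s)\overline{\psi_\zeta(s)}\,e^{2\langle\rho,s\rangle}\,ds\ge0 .$$
\end{corollary}

\begin{proof}
Let $t=e^{-\varepsilon}$. By (\ref{HL}), $\varphi_\lambda(e^{i\varepsilon\xi})\to\psi_\xi(s)$ as $\varepsilon\to0$ and $\varepsilon\lambda\to s$. The terms of $K(e^{i\varepsilon\xi},e^{i\varepsilon\eta},e^{-i\varepsilon\zeta})$ are $O(e^{-\varepsilon\langle\rho,\lambda\rangle})$. Hence $\varepsilon^nK$ converges, as a Riemann sum, to a positive multiple of the integral.
\end{proof}

\section{Hermitian $4\times4$ matrices with entries of dimension $2k$}

We now turn to the archimedean problem; the notation is independent of Sections 2--4. Consider the complete graph on $\{1,2,3,4\}$. It has six edges $e$ and seven cycles $C$, namely four triangles and three quadrangles. A Hermitian $4\times4$ matrix $X$ over $\R$, $\C$ or $\mathbb H$ has the invariants
$$a_i=X_{ii},\qquad r_e=|X_e|,\qquad Y_C=\re\,(\text{product of the entries along }C)=:c_C\prod_{e\in C}r_e .$$
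They determine $f_X(u):=\det(\mathrm{diag}(u_1,\dots,u_4)-X)$, where Moore's determinant is used over $\mathbb H$. Indeed, $f_X(u)$ is the sum, over all coverings of $\{1,2,3,4\}$ by disjoint vertices $i$, edges $e$ and cycles $C$, of the products of the factors
\begin{equation}\label{factors}
u_i-a_i,\qquad -r_e^2,\qquad -2Y_C .
\end{equation}

We shall use $(a,r,c)$ as free coordinates. Write $g_i$ for the coordinate $c_C$ of the triangle which omits $i$. Write $h_l$ $(l=1,2,3)$ for that of the quadrangle in which $l$ is opposite to $4$. With $\{l,m,n\}=\{1,2,3\}$ put
$$\Phi(c):=1-\sum_{i=1}^4g_i^2-\sum_{l=1}^3h_l^2+2\sum_{l=1}^3h_l(g_lg_4+g_mg_n)-2h_1h_2h_3-4g_1g_2g_3g_4 .$$
This polynomial is invariant under $S_4$. For a quaternionic matrix we may make the last column real by a diagonal conjugation. The $c_C$ are then the half traces of three elements of $SU(2)$, of their products in pairs, and of one triple product. By the theorem of Fricke and Vogt \cite{Go}, $\Phi$ generates the ideal of all polynomial relations between these seven functions.

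Let $D\subset\R^7$ be the connected component of $\{\Phi>0\}$ which contains $0$, and let
$$\mathcal X:=\{X=(a,r,c):\ a\in\R^4,\ r\in\,]0,\infty[^6,\ c\in D\}.$$
On $\mathcal X$ we define $Y_C$ and $f_X$ by the formulas above. The principal minors of $X$ are the coefficients of $f_X$ with the usual signs, and $\chi_X(u):=f_X(u,u,u,u)$. For $k>2$ we equip $\mathcal X$ with the $S_4$-invariant probability measure
\begin{equation}\label{gauss}
\mathrm{const}\cdot e^{-\sum a_i^2/2-\sum r_e^2}\ \prod_er_e^{2k-1}\cdot\Phi(c)^{k-3}\,da\,dr\,dc ,
\end{equation}
and we write $\E$ for the expectation. The next lemma shows in particular that (\ref{gauss}) has finite mass.

\begin{lemma}\label{coordinates}
Let $A$ be the complex Hermitian $3\times3$ matrix with diagonal $a_1,a_2,a_3$ and $A_{12}=r_{12}$, $A_{23}=r_{23}$, $A_{31}=r_{13}e^{i\vartheta}$, where $0<\vartheta<\pi$. Let $V$ be a positive definite complex $3\times3$ matrix. For distinct $i,j,l\le3$ put
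$$r_{i4}^2=V_{ii},\quad Y_{123}=\re(A_{12}A_{23}A_{31}),\quad Y_{ij4}=\re(A_{ij}V_{ji}),\quad Y_{ilj4}=\re(A_{il}A_{lj}V_{ji}).$$
Then $(A,a_4,V)$ are coordinates on $\mathcal X$. Under (\ref{gauss}), the $a_i$, the $r_{ij}$ $(i,j\le3)$, $\vartheta$ and $V$ are independent, with densities proportional to
\begin{equation}\label{densities}
e^{-a^2/2},\qquad r^{2k-1}e^{-r^2},\qquad\sin^{2k-2}\vartheta,\qquad(\det V)^{k-3}e^{-\tr V}.
\end{equation}
Moreover, with $u':=\mathrm{diag}(u_1,u_2,u_3)$,
\begin{equation}\label{schur}
f_X(u)=(u_4-a_4)\det(u'-A)-\tr\bigl(V\,\mathrm{adj}(u'-A)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_{ij}:=V_{ij}/(r_{i4}r_{j4})$, and let $\eta_l:=A_{mn}\omega_{nm}/r_{mn}$ for the cyclic permutations $(l,m,n)$ of $(1,2,3)$. Then $g_4=\cos\vartheta$, $g_l=\re\eta_l$ and $h_l=\re(e^{-i\vartheta}\eta_l)$. Equivalently,
$$\eta_l=i\,(h_l-g_le^{i\vartheta})/\sin\vartheta .$$
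Insert this into $\det\omega=1-\sum_l|\eta_l|^2+2\re(e^{-i\vartheta}\eta_1\eta_2\eta_3)$. Since
\begin{align*}
\sin^2\vartheta\cdot|\eta_l|^2&=h_l^2+g_l^2-2h_lg_lg_4,\\
\sin^2\vartheta\cdot\re(e^{-i\vartheta}\eta_1\eta_2\eta_3)&=-h_1h_2h_3+\textstyle\sum_lh_lg_mg_n-2g_1g_2g_3g_4,
\end{align*}
we obtain the factorization
\begin{equation}\label{factor}
\Phi(c)=\sin^2\vartheta\cdot\det\omega .
\end{equation}
The set $D'$ of all $c$ with $|g_4|<1$ and $\omega$ positive definite is open, connected and bounded, and it contains $0$. By (\ref{factor}) it lies in $\{\Phi>0\}$. On $D'$ we have $\sin^2\vartheta\ge\Phi$ and $\det\omega\ge\Phi$, so $D'$ is closed in $\{\Phi>0\}$. Thus $D'=D$.

The densities follow from (\ref{factor}), from $dc=\sin^4\vartheta\,d\vartheta\,d\omega$, and from $dV=\mathrm{const}\cdot\prod_ir_{i4}^5\,dr_{i4}\,d\omega$. Finally, both sides of (\ref{schur}) are affine in $V$. They agree for $V=bb^*$ with $b\in\C^3$, where $X$ is a complex matrix, and for $V=0$. Hence they agree for all $V$.
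\end{proof}

Let $\alpha_1,\alpha_2,\alpha_3$ be the eigenvalues of $A$, with orthonormal eigenvectors $v_i$. By (\ref{schur}),
\begin{equation}\label{arrow}
\chi_X(u)=\det(u-A)\Bigl(u-a_4-\sum_{i=1}^3\frac{w_i}{u-\alpha_i}\Bigr),\qquad w_i=v_i^*Vv_i\ge0 .
\end{equation}
Hence $\chi_X$ has real roots $x_1\ge\dots\ge x_4$ which interlace with the $\alpha_i$. We call $x$ the spectrum of $X$. If $x_4>0$, then $A$ is positive definite. By the $S_4$-symmetry of $\mathcal X$, all principal minors of $X$ are then positive.

Let $\mathcal P$ be the polynomial algebra generated by the $a_i$, $r_e^2$ and $Y_C$, graded by the degree in $(a,r)$. The symmetric polynomials in $x$ form the graded subalgebra $\mathcal S$ generated by the coefficients $e_1(x),\dots,e_4(x)$ of $\chi_X$. On $\mathcal S$ we have the Dunkl Laplacian
$$L_k=\sum_i\partial_i^2+2k\sum_{i<j}\frac{\partial_i-\partial_j}{x_i-x_j}.$$
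Let $E_e$ be the operator on $\mathcal P$ which counts the degree in $r_e$.

\begin{lemma}\label{laplace}
There are operators $\Delta_e$ on $\mathcal P$ of degree $-2$ such that:
\begin{enumerate}
\item[\rm(1)] Each $E_e-\frac12\Delta_e$ is symmetric with respect to (\ref{gauss}).
\item[\rm(2)] $\Delta:=\sum_i\partial_{a_i}^2+\frac12\sum_e\Delta_e$ restricts to $L_k$ on $\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry it suffices to construct $\Delta_e$ for $e=\{3,4\}$. Fix $A$, $a_4$ and the upper left $2\times2$ block of $V$, and write this block as the Gram matrix of $b_1,b_2\in\C^2$. Define $b_3\in\C^2$ and $\sigma>0$ by $V_{j3}=\langle b_j,b_3\rangle$ for $j=1,2$ and $V_{33}=|b_3|^2+\sigma^2$. By (\ref{densities}), the conditional density of $(b_3,\sigma)$ is proportional to $\sigma^{2k-5}e^{-|b_3|^2-\sigma^2}$. So (1) holds for
$$\Delta_e:=\Delta_{b_3}+\partial_\sigma^2+(2k-5)\sigma^{-1}\partial_\sigma .$$

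Identify $\C^2$ with $\mathbb H=\C\oplus\C j$. The $Y_C$ are then the invariants of the quaternionic matrix obtained by bordering $A$ with the column $(b_1,b_2,b_3)$. If $e\in C$, then $Y_C=\re(p_C\overline{b_3})$, where $p_C$ is the product of the entries along the path $C\setminus e$ from $3$ to $4$. With $\partial_e:=\partial/\partial(r_e^2)$ and $\partial_C:=\partial/\partial Y_C$, the chain rule gives
\begin{equation}\label{Deltae}
\Delta_e=4r_e^2\partial_e^2+4k\,\partial_e+4\sum_{C\ni e}Y_C\partial_e\partial_C+\sum_{C,C'\ni e}\re(p_C\overline{p_{C'}})\,\partial_C\partial_{C'} .
\end{equation}
The four paths are $314$, $324$, $3214$ and $3124$. For the pair $3214$, $3124$, the identity $\re(ab)+\re(a\bar b)=2\re a\re b$ yields
$$\re(p_C\overline{p_{C'}})=2Y_{123}Y_{124}-r_{12}^2Y_{3142}.$$
For every other pair, $\re(p_C\overline{p_{C'}})$ is the product of the $r^2$ over the common edges of the two paths, multiplied for $C\neq C'$ by the $Y$ of the cycle formed by the remaining edges. Hence $\Delta_e$ preserves $\mathcal P$.

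These identities hold for all quaternionic matrices. For $k=2$, therefore, (\ref{Deltae}) describes the Laplacian in the entry $X_e$, and $\Delta$ describes the Laplacian on the Hermitian matrices over $\mathbb H$. Its radial part is $L_2$. Let $p=e_i(x)$ or $p=e_i(x)e_j(x)$. Then $\Delta p-L_2p$ vanishes on all quaternionic matrices. It has degree at most $6$, and thus degree at most $2$ in $c$. As $\Phi$ has degree $4$, it vanishes identically by the theorem of Fricke and Vogt. A second order operator on $\mathcal S$ which annihilates the constants is determined by these $p$. This proves (2) for $k=2$.

Passing from $2$ to $k$ adds $2(k-2)\sum_e\partial_e$ to $\Delta$, and it adds $2(k-2)\sum_{i<j}(\partial_i-\partial_j)/(x_i-x_j)$ to $L_k$. By (\ref{factors}), $\partial_{\{i,j\}}f_X=-\partial_{u_i}\partial_{u_j}f_X$. So both sums are derivations which map $\chi_X$ to $-\chi_X''/2$. They agree on $\mathcal S$, and (2) follows.
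\end{proof}

\section{Product formulas for Heckman-Opdam functions of type $A_3$}

Let $P_\mu$ be the monic Jack polynomials in four variables with parameter $1/k$. We use the following facts from Chapter VI of \cite{M2}. The polynomial $P_\mu$ is a linear combination of the monomial symmetric functions $m_\nu$ with $\nu\le\mu$ in the dominance order. The coefficients are nonnegative and depend analytically on $k>0$. The value $P_\mu(\mathbf 1)$ at $\mathbf 1=(1,1,1,1)$ grows polynomially in $\mu$. We also use that the generalized Hermite polynomials $e^{-L_k/2}P_\mu$ form a complete orthogonal system of symmetric functions for the weight
\begin{equation}\label{ensemble}
e^{-|x|^2/2}\prod_{i<j}|x_i-x_j|^{2k};
\end{equation}
see \cite{BF}.

Fix $y\in\,]0,\infty[^4$. Let $y\cdot X\in\mathcal X$ be obtained from $X$ by $a_i\mapsto y_ia_i$ and $r_{ij}\mapsto\sqrt{y_iy_j}\,r_{ij}$. This multiplies the principal minor on a set $J$ by $\prod_{i\in J}y_i$. We denote the spectra of $X$ and $y\cdot X$ by $x$ and $z$.

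\begin{proposition}\label{jack}
For $k>2$ and all partitions $\mu$ with at most four parts,
\begin{equation}\label{condexp}
\E\bigl(P_\mu(z)\,|\,x\bigr)=P_\mu(x)P_\mu(y)/P_\mu(\mathbf 1).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal P_m$ and $\mathcal S_m$ be the homogeneous components of degree $m$. For $p\in\mathcal P_m$ let $\hat p$ be $p$ minus its orthogonal projection onto $\mathcal P_{<m}$. Define an inner product on $\mathcal P_m$ by $[p,p']:=\E(\hat p\,\hat p')$.

The operators $a_i\partial_{a_i}-\partial_{a_i}^2$ and $E_e-\frac12\Delta_e$ are symmetric and preserve the filtration by degree. On terms of top degree they count the degree in $a_i$ and $r_e$. Hence monomials with different multidegrees in $(a,r)$ are orthogonal for $[\,.\,,.\,]$. It follows that the operator $D_yp(X):=p(y\cdot X)$ is self-adjoint on $\mathcal P_m$.

Let $\mathcal N$ be the sum of these ten operators. By Lemma \ref{laplace}, $\mathcal Np=mp-L_kp$ for $p\in\mathcal S_m$. The equations $\E(\mathcal Np)=0$ determine all symmetric moments of $x$ recursively, and they show that $x$ has the density (\ref{ensemble}). For $p\in\mathcal S_m$, the polynomial $e^{-L_k/2}p$ is an eigenvector of $\mathcal N$ with eigenvalue $m$. The eigenvalues of $\mathcal N$ on $\mathcal P_{<m}$ are smaller. Therefore $\hat p=e^{-L_k/2}p$, and the $P_\mu$ are orthogonal for $[\,.\,,.\,]$.

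Now let $p\in\mathcal P_m$, and let $p^\natural$ be its $[\,.\,,.\,]$-orthogonal projection onto $\mathcal S_m$. The function $\hat p$ is orthogonal to all Hermite polynomials of degree different from $m$. By completeness, $\E(\hat p\,|\,x)=\widehat{p^\natural}$. By induction on $m$, the difference $\E(p\,|\,x)-p^\natural$ is a polynomial of degree less than $m$. It is also homogeneous of degree $m$, because (\ref{gauss}) is a homogeneous measure multiplied by $e^{-|x|^2/2}$. Hence $\E(p\,|\,x)=p^\natural$. Consequently,
$$\mathcal Tp:=\E(p(z)\,|\,x)=(D_yp)^\natural$$
defines a self-adjoint operator on $\mathcal S_m$.

If $x_4>0$, the principal minors of $X$ are positive, and thus $0<e_j(z)\le Ce_j(x)$. The polynomial $P_\mu$ is a linear combination of the products $e_{\nu'}$ of elementary symmetric functions with $\nu\le\mu$. Therefore $|\mathcal TP_\mu(x)|\le Cx^\mu$ for $x_1\ge\dots\ge x_4>0$. So the Newton polytope of $\mathcal TP_\mu$ lies in the convex hull of $S_4\mu$, and $\mathcal TP_\mu$ is a linear combination of the $P_\nu$ with $\nu\le\mu$. A self-adjoint operator which is triangular in an orthogonal basis is diagonal. Thus $\mathcal TP_\mu$ is a multiple of $P_\mu$.

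Finally, $|x-\mathbf 1|^2=\sum(a_i-1)^2+2\sum r_e^2$, and $D$ is bounded. Hence $P_\mu(z)\to P_\mu(y)$ uniformly as $x\to\mathbf 1$. This identifies the eigenvalue.
\end{proof}

The Wishart density in (\ref{densities}) is not integrable for $k\le2$. However, the pair $(x,z)$ depends on only five linear functionals of $V$, and their joint distribution exists in a larger range.

\begin{lemma}\label{five}
Let $k\ge1$ and $v_1,\dots,v_5\in\C^3$. Then there is a probability measure on $[0,\infty[^5$ with the Laplace transform $\det(1+\sum_is_iv_iv_i^*)^{-k}$.
\end{lemma}

\begin{proof}
After a unitary change of basis, the third coordinates of $v_1$ and $v_2$ vanish. Write
$$Q:=\sum_is_iv_iv_i^*=\begin{pmatrix}Q_0&m\\ m^*&\gamma\end{pmatrix},\qquad\gamma=\sum_is_i|v_{i3}|^2 .$$
Fix $b_1,b_2\in\C^2$ with Gram matrix $V_0$. Let $b_3\in\C^2$ have the density $\pi^{-2}e^{-|b_3|^2}$, and put $w_i:=|\sum_j\overline{v_{ij}}\,b_j|^2$. A Gaussian integration shows that $w$ has the Laplace transform
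\begin{equation}\label{condlap}
(1+\gamma)^{-2}\exp\Bigl(-\tr V_0\bigl(Q_0-\tfrac{mm^*}{1+\gamma}\bigr)\Bigr).
\end{equation}
If $v_{i3}=0$, then $w_i$ is constant. Otherwise $w_i=|v_{i3}|^2|b_3-p_i|^2$ for some point $p_i\in\C^2=\R^4$. There are at most three such points, so they lie in a real affine plane $\Pi$. Then
$$|b_3-p_i|^2=|b_\Pi-p_i|^2+\varrho,$$
where $b_\Pi$ is the projection of $b_3$ onto $\Pi$, and $\varrho=\mathrm{dist}(b_3,\Pi)^2$ is independent of $b_\Pi$. With $d=\mathrm{dist}(0,\Pi)$, the Laplace transform of $\varrho$ is $(1+s)^{-1}e^{-d^2s/(1+s)}$.

Replace $\varrho$ by an independent variable with the Laplace transform $(1+s)^{1-k}e^{-d^2s/(1+s)}$. For $k\ge1$ it exists as a Poisson mixture of gamma distributions. The only effect on (\ref{condlap}) is that the exponent $-2$ becomes $-k$. Now average over $V_0$ with the complex $2\times2$ Wishart distribution of parameter $k$, which exists for $k\ge1$. The result is
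$$(1+\gamma)^{-k}\det\bigl(1+Q_0-\tfrac{mm^*}{1+\gamma}\bigr)^{-k}=\det(1+Q)^{-k}.\qedhere$$
\end{proof}

Let $C:=\{s\in\R^4:s_1\ge\dots\ge s_4\}$. Let $F(\lambda,k;s)$, with $\lambda\in\C^4$, be the Heckman-Opdam function for the roots $e_i-e_j$, extended in the direction $\mathbf 1$ by an exponential. With $\rho=\frac k2(3,1,-1,-3)$ we have
\begin{equation}\label{Fjack}
F(\mu+\rho,k;s)=P_\mu(e^s)/P_\mu(\mathbf 1).
\end{equation}
The associated Bessel function is $J_k(s,\lambda)=\lim_{\varepsilon\to0}F(\lambda/\varepsilon,k;\varepsilon s)$, where the convergence is locally uniform \cite{dJ}.

\begin{theorem}\label{mainB}
Let $k\ge1$ be real and $s,s'\in C$. Then there are unique probability measures $\nu_{s,s'}$ and $\nu^0_{s,s'}$ on $C$, supported in the convex hull of $S_4(s+s')$, such that for all $\lambda\in\C^4$,
\begin{align*}
F(\lambda,k;s)F(\lambda,k;s')&=\int_CF(\lambda,k;u)\,d\nu_{s,s'}(u),\\
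J_k(s,\lambda)J_k(s',\lambda)&=\int_CJ_k(u,\lambda)\,d\nu^0_{s,s'}(u).
\end{align*}
\end{theorem}

\begin{proof}
Put $y=e^{s'}$. We first extend (\ref{condexp}) to $k\ge1$. Let $y':=\mathrm{diag}(y_1,y_2,y_3)$. In the coordinates of Lemma \ref{coordinates}, $y\cdot X$ is given by $\tilde A=y'^{1/2}Ay'^{1/2}$, $y_4a_4$ and $y_4y'^{1/2}Vy'^{1/2}$. Let $\alpha_4,\alpha_5,\alpha_6$ be the eigenvalues of $\tilde A$, and let $v_4,v_5,v_6$ be the images of corresponding orthonormal eigenvectors under $(y_4y')^{1/2}$. Then
\begin{equation}\label{arrow2}
\chi_{y\cdot X}(u)=\det(u-\tilde A)\Bigl(u-y_4a_4-\sum_{i=4}^6\frac{w_i}{u-\alpha_i}\Bigr),\qquad w_i=v_i^*Vv_i .
\end{equation}
Almost surely $A$ is invertible, and then
\begin{equation}\label{relation}
\sum_{i=4}^6\frac{v_iv_i^*}{\alpha_i}=y_4A^{-1}=y_4\sum_{i=1}^3\frac{v_iv_i^*}{\alpha_i}.
\end{equation}

Now let $k\ge1$. Choose $A$ and $a_4$ with the densities (\ref{densities}). Given these, choose $(w_1,\dots,w_5)$ according to Lemma \ref{five}, and define $w_6$ by
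$$\sum_{i=4}^6w_i/\alpha_i=y_4\sum_{i=1}^3w_i/\alpha_i .$$
By (\ref{relation}), the conditional Laplace transform of $(w_1,\dots,w_6)$ near $0$ is $\det(1+\sum_{i\le6}s_iv_iv_i^*)^{-k}$. In particular $w_6$ is gamma distributed and thus nonnegative. So the right hand sides of (\ref{arrow}) and (\ref{arrow2}) have real roots, which we call $x$ and $z$. For $k>2$, this pair has the same distribution as before.

For symmetric polynomials $p,p'$, the conditional expectation of $p(x)p'(z)$ given $(A,a_4)$ is obtained by differentiating $\det(1+Q)^{-k}$ at $Q=0$. By (\ref{schur}), the directions of differentiation are polynomial in $A$. The result is a polynomial in $k$, $a_4$ and the entries of $A$. Hence $\E(p(x)p'(z))$ is real analytic in $k\ge1$. It follows that $x$ still has the density (\ref{ensemble}), and that the identities
$$\E\bigl(P_\mu(z)p(x)\bigr)=\E\bigl(P_\mu(x)p(x)\bigr)\cdot P_\mu(y)/P_\mu(\mathbf 1)$$
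extend from $k>2$ to $k\ge1$. The symmetric polynomials are dense in the $L^2$-space of $x$. Thus (\ref{condexp}) holds for all $k\ge1$.

Consider the conditional distribution of $z$ given $x$, where $x_4>0$. By interlacing, $A$ and $\tilde A$ are positive definite and $z_3>0$. The definition of $w_6$ gives $\prod z_i=\prod x_iy_i$, so $z_4>0$ as well. Let $\omega_j=(1^j,0^{4-j})$, and use (\ref{condexp}) with $\mu=n\omega_j$. We have $z^\mu\le P_\mu(z)$ and $P_\mu(x)\le P_\mu(\mathbf 1)x^\mu$. Letting $n\to\infty$ we obtain $z^{\omega_j}\le x^{\omega_j}y^{\omega_j}$ almost surely. So $\log z$ lies in the convex hull of $S_4(\log x+s')$.

In view of (\ref{Fjack}), we have found $\nu_{s,s'}$ for almost all $s=\log x$ such that the first formula holds for all $\lambda=\mu+\rho$. By weak compactness such a measure exists for all $s\in C$. It is unique because the $P_\mu$ span the symmetric polynomials.

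Write $\lambda=\rho+\sum_{j=1}^4n_j\omega_j$. By Proposition 6.1 of \cite{O},
$$|F(\lambda,k;u)|\le\sqrt{24}\,\exp\max_{w\in S_4}\re\langle w\lambda,u\rangle .$$
For large $M$, the difference of the two sides of the first formula, multiplied by $e^{-M\sum n_j}$, is therefore bounded on $\{\re n_j\ge0\}$. It is entire and vanishes at all nonnegative integers $n_j$. By Carlson's theorem, applied in each variable, it vanishes identically.

Finally, the images of $\nu_{\varepsilon s,\varepsilon s'}$ under $u\mapsto u/\varepsilon$ are supported in the convex hull of $S_4(s+s')$. Any weak limit point for $\varepsilon\to0$ satisfies the second formula. It is unique by the injectivity of the Dunkl transform.
\end{proof}

\begin{remark}
By uniqueness, $\delta_s*\delta_{s'}:=\nu_{s,s'}$ and $\delta_s*\delta_{s'}:=\nu^0_{s,s'}$ define weakly continuous, commutative, associative and probability-preserving convolutions on $C$ with identity $\delta_0$. For $k=1,2$ they describe products and sums of complex and quaternionic $4\times4$ matrices. The proof depends on the fact that the product in (\ref{factor}) is symmetric in all four indices. We know no analogue of this for five indices, and the method does not decide the case $A_n$ with $n\ge4$.
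\end{remark}

\begin{thebibliography}{BMR}

\bibitem[BF]{BF} T.H. Baker, P.J. Forrester, The Calogero-Sutherland model and generalized classical polynomials. Comm. Math. Phys. 188 (1997).

\bibitem[BFS]{BFS} R. Bezrukavnikov, M. Finkelberg, V. Schechtman, Factorizable Sheaves and Quantum Groups. Lecture Notes in Math. 1691, Springer, 1998.

\bibitem[BBO]{BBO} P. Biane, P. Bougerol, N. O'Connell, Continuous crystal and Duistermaat-Heckman measure for Coxeter groups. Adv. Math. 221 (2009).

\bibitem[Bo]{Bo} A. Borel, Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup. Invent. Math. 35 (1976).

\bibitem[BS]{BS} M. Bo\.zejko, R. Speicher, Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces. Math. Ann. 300 (1994).

\bibitem[BMR]{BMR} M. Brou\'e, G. Malle, R. Rouquier, Complex reflection groups, braid groups, Hecke algebras. J. Reine Angew. Math. 500 (1998).

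\bibitem[BW]{BW} N. Budur, B. Wang, Absolute sets and the decomposition theorem. Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[CGL]{CGL} E.A. Carlen, J.S. Geronimo, M. Loss, On the Markov sequence problem for Jacobi polynomials. Adv. Math. 226 (2011).

\bibitem[Ca]{Ca} W. Casselman, The unramified principal series of $p$-adic groups I. Compositio Math. 40 (1980).

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup, R. Howe, Almost $L^2$ matrix coefficients. J. Reine Angew. Math. 387 (1988).

\bibitem[dJ]{dJ} M. de Jeu, Paley-Wiener theorems for the Dunkl transform. Trans. Amer. Math. Soc. 358 (2006).

\bibitem[Go]{Go} W.M. Goldman, Trace coordinates on Fricke spaces of some simple hyperbolic surfaces. In: Handbook of Teichm\"uller Theory II, EMS, 2009.

\bibitem[GM]{GM} V. Gorin, A.W. Marcus, Crystallization of random matrix orbits. Int. Math. Res. Not. (2020).

\bibitem[HO]{HO} G.J. Heckman, E.M. Opdam, Yang's system of particles and Hecke algebras. Ann. of Math. 145 (1997).

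\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi, T. Tanisaki, $D$-Modules, Perverse Sheaves, and Representation Theory. Birkh\"auser, 2008.

\bibitem[KS]{KS} M. Kapranov, V. Schechtman, Perverse sheaves over real hyperplane arrangements. Ann. of Math. 183 (2016); arXiv:1403.5800.

\bibitem[M1]{M1} I.G. Macdonald, Spherical Functions on a Group of $p$-adic Type. Ramanujan Institute, Madras, 1971.

\bibitem[M2]{M2} I.G. Macdonald, Symmetric Functions and Hall Polynomials. 2nd ed., Oxford Univ. Press, 1995.

\bibitem[M3]{M3} I.G. Macdonald, Orthogonal polynomials associated with root systems. S\'em. Lothar. Combin. 45 (2000).

\bibitem[MS]{MS} C. McSwiggen, S. Sahi, The Opdam-Cherednik kernel is the Laplace transform of a positive measure. arXiv:2606.15185.

\bibitem[O]{O} E.M. Opdam, Harmonic analysis for certain representations of graded Hecke algebras. Acta Math. 175 (1995).

\bibitem[P1]{P1} J. Parkinson, Buildings and Hecke algebras. J. Algebra 297 (2006).

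\bibitem[P2]{P2} J. Parkinson, Spherical harmonic analysis on affine buildings. Math. Z. 253 (2006).

\bibitem[RaV]{RaV} M. Rahman, A. Verma, Product and addition formulas for the continuous $q$-ultraspherical polynomials. SIAM J. Math. Anal. 17 (1986).

\bibitem[RR]{RR} H. Remling, M. R\"osler, Convolution algebras for Heckman-Opdam polynomials derived from compact Grassmannians. arXiv:0911.5123.

\bibitem[R1]{R1} M. R\"osler, Bessel convolutions on matrix cones. Compos. Math. 143 (2007).

\bibitem[R2]{R2} M. R\"osler, Positive convolution structure for a class of Heckman-Opdam hypergeometric functions of type BC. J. Funct. Anal. 258 (2010).

\bibitem[RV]{RV} M. R\"osler, M. Voit, Dunkl theory, convolution algebras, and related Markov processes. arXiv:2609.26394.

\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, Periods and harmonic analysis on spherical varieties. Ast\'erisque 396 (2017).

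\bibitem[Si]{Si} C. Simpson, Subspaces of moduli spaces of rank one local systems. Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).

\bibitem[Ti]{Ti} J. Tits, Reductive groups over local fields. Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979.

\bibitem[V]{V} M. Voit, Product formulas for a two-parameter family of Heckman-Opdam hypergeometric functions of type BC. arXiv:1310.3075.

\end{thebibliography}

\end{document}
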